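\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newcommand{\tow}{\operatorname{tow}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\Ent}{\operatorname{Ent}}
\newcommand{\KL}{\operatorname{KL}}
\newcommand{\F}{\mathbb F}
\newcommand{\Ex}{\mathbb E}
\newcommand{\sC}{\mathsf C}
\newcommand{\sE}{\mathsf E}
\newcommand{\sM}{\mathsf M}
\newcommand{\sR}{\mathsf R}

\title{The induced removal lemma requires a tower of height $\Theta(1/\epsilon)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The induced removal lemma states that a graph which is $\epsilon$-far from being induced $H$-free has induced $H$-density at least $\delta_H(\epsilon)>0$. The known bounds on $1/\delta_H(\epsilon)$ were quasi-polynomial from below and tower-type from above. We prove that for almost every graph $H$ the truth is a tower of twos of height $\Theta(1/\epsilon)$. The same holds for the query complexity of testing induced $H$-freeness, even with adaptive queries and two-sided error. We also prove the tower lower bound for the matrix removal lemma, with one forbidden submatrix over any alphabet of at least three letters.
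\end{abstract}

\section{Introduction}

Let $\tow(0)=1$, $\tow(i+1)=2^{\tow(i)}$ and $\tow(x)=\tow(\lfloor x\rfloor)$. An $n$-vertex graph, or an $n\times n$ matrix, is \emph{$\epsilon$-far} from a property if at least $\epsilon n^2$ pairs, or entries, must be changed to obtain the property. For a graph $H$ on $r\ge2$ vertices, the \emph{induced $H$-density} of an $n$-vertex graph is its number of induced embeddings of $H$ divided by $n^r$. Let $\delta_H(\epsilon)$ be the infimum of this density over all graphs that are $\epsilon$-far from being induced $H$-free.

\paragraph{Previous results.}
The known general bounds in removal lemmas, starting with that of Ruzsa and Szemer\'edi \cite{RS}, are of tower type or worse. A central question is whether such bounds are ever necessary for a fixed forbidden pattern; see the surveys \cite{CFs,GS}. Gowers \cite{Gow} proved that they are necessary in the regularity lemma, but this gives no lower bound for removal.

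Alon, Fischer, Krivelevich and Szegedy \cite{AFKS} proved that $\delta_H(\epsilon)>0$. The best upper bound, due to Conlon and Fox \cite{CF}, is $1/\delta_H(\epsilon)\le\tow(\epsilon^{-O(1)})$. For non-induced removal, Fox \cite{Fox} reduced the height to $O_H(\log(1/\epsilon))$. The best lower bounds have the form $(1/\epsilon)^{\Omega(\log(1/\epsilon))}$ and come from Behrend's construction \cite{RS,Alon,AS}. To our knowledge nothing larger was known for any finite family of forbidden graphs. (For infinite families the growth can be arbitrary \cite{ASm}.)

For ordered matrices over a finite alphabet, the removal lemma is due to Alon, Ben-Eliezer and Fischer \cite{ABF}. Alon and Ben-Eliezer \cite{AB} asked when its enormous bounds can be made reasonable. Extending \cite{AFN}, they proved polynomial bounds for finite binary families closed under row permutations. For ternary matrices there is a Behrend-type lower bound \cite{FR,AB}. Recently OpenAI \cite{OAI} disproved polynomial removal for ordered binary matrices, and Wang \cite{Wang} gave a $4\times4$ example with $1/\delta\ge\exp(\Omega(\epsilon^{-1/2}))$.

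\paragraph{New results.}
We show that towers are necessary, and for graphs we determine their height up to a constant factor. ``Almost every'' refers to a proportion tending to $1$ as $r\to\infty$.

\begin{theorem}\label{main}
\begin{enumerate}
\item[(a)] For almost every graph $H$ on $r$ vertices there is $c>0$ such that the following holds. For all small $\epsilon>0$ and all $n\ge n_0(H,\epsilon)$, some $n$-vertex graph is $\epsilon$-far from being induced $H$-free and has induced $H$-density at most $1/\tow(c/\epsilon)$.
\item[(b)] For every graph $H$ and all small $\epsilon>0$, we have $1/\delta_H(\epsilon)\le\tow(20/\epsilon)$.
\end{enumerate}
Thus $1/\delta_H(\epsilon)=\tow(\Theta_H(1/\epsilon))$ for almost every $H$.
\end{theorem}

In particular, Fox's logarithmic height does not extend to induced removal.

\begin{cor}\label{test}
For almost every $H$, the query complexity of $\epsilon$-testing induced $H$-freeness in the adjacency matrix model is $\tow(\Theta_H(1/\epsilon))$. The lower bound holds for adaptive testers with two-sided error.
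\end{cor}

\begin{theorem}\label{matrix}
Fix a finite alphabet $\Gamma$ with $|\Gamma|\ge3$. For almost every $r\times r$ matrix $A$ over $\Gamma$ there is $c>0$ such that the following holds. For all small $\epsilon>0$ and all large $n$, some $n\times n$ matrix over $\Gamma$ is $\epsilon$-far from having no ordered copy of $A$, while at most $n^{2r}/\tow(c/\epsilon)$ of its submatrices equal $A$, even up to permutations of rows and columns.
\end{theorem}

So the lemma of \cite{ABF} has no elementary bound even for one forbidden submatrix. Also, the polynomial bounds of \cite{AFN,AB} give way to a tower lower bound when one letter is added to the alphabet.

\paragraph{The idea.}
Forbidding an induced pattern can express a rule of the form ``if these edges are present, then so is that one''. We build a fixed system of such rules. Each vertex carries labels $x_0,\dots,x_h$, where $h=\Theta(1/\epsilon)$ and the lengths of the labels grow like a tower. About a $1/h$ fraction of the pairs is devoted to each level $j$. A constant fraction of those pairs record whether two level-$j$ labels agree in one symbol of an error-correcting code.

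The rules deduce equality of level-$j$ labels from these agreements. The bookkeeping for this deduction needs only exponentially shorter strings, so it can be checked using equalities at level $j-1$. A last rule forbids equality at level $h$. Only this rule is violated, and very rarely. The main work is to show that the deduction survives any $\epsilon n^2$ edits, with no build-up of errors over the levels.

Propagating a constraint through sparse entries, and selecting constraints by anchor vertices, are ideas from \cite{OAI,Wang}. Exponentially growing levels go back to \cite{Gow}. Our code follows the expander construction of Alon, Edmonds and Luby \cite{AEL}, and our certificates use random self-reduction \cite{BLR,AKKLR}. The upper bound combines the method of \cite{CF} with the entropy potential of \cite{Fox}.

\section{Rules, and three tools}

Fix finitely many binary relation symbols. A \emph{structure} is a finite set $\Omega$ with a relation $\sR\subseteq\Omega^2$ for each symbol. An \emph{atom} is an expression $\sR(u,v)$ in two distinct variables. A \emph{rule} has finitely many atoms as \emph{premises}, and a \emph{conclusion} that is either an atom or ``false''. We require that every variable occurs in a premise, that no two atoms of the rule use the same unordered pair of variables, and that these pairs form a bipartite graph. A \emph{violation} is an assignment of elements of $\Omega$, not necessarily distinct, that makes all premises true and the conclusion false.

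\begin{theorem}\label{rules}
There are a finite set of symbols, a finite set of rules and $\kappa>0$ such that, for every sufficiently large power of two $q$, some structure $(\Omega,(\sR))$ has the following properties.
\begin{enumerate}
\item[(i)] Each rule is violated by at most a $1/\tow(q/3)$ fraction of the assignments.
\item[(ii)] If relations $\sR'$ on $\Omega$ satisfy $|\sR\setminus\sR'|\le\kappa|\Omega|^2/q$ for all symbols, then $(\Omega,(\sR'))$ violates some rule.
\end{enumerate}
\end{theorem}

We prove this in Sections 3 and 4. All finite sets carry the uniform measure, denoted by $\mu$.

\subsection{A layered code}

Call the elements of $I_t=\{0,1\}^{2t}$, $0\le t\le m$, the \emph{nodes} of depth-$m$ code. The element of $I_0$ is the \emph{root} and the elements of $I_m$ are the \emph{leaves}.

\begin{lemma}\label{code}
There are absolute constants $d$ and $L$, with $4\mid d$, such that for every $m\ge1$ the following exist: an $\F_2$-space $V(m)$ of dimension at least $2^m$; a linear map $\phi_g$ on $V(m)$ for each node $g$; and, for each $g\in I_t$ with $t<m$, a list of $d$ \emph{children} in $I_{t+1}$, computable in time polynomial in $m$. Counting children by their positions in the list, we have:
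\begin{enumerate}
\item[(a)] $\phi_{\rm root}$ is the identity, and $\phi_g$ takes at most $L$ values if $g$ is a leaf.
\item[(b)] The values $\phi_{g'}(S)$ at any $d/2$ children $g'$ of $g$ determine $\phi_g(S)$.
\item[(c)] If $U\subseteq I_{t+1}$ and $\mu(U)\le1/8$, then at most a fraction $\rho:=1/200$ of the nodes of $I_t$ have more than $d/4$ children in $U$.
\end{enumerate}
\end{lemma}

\begin{proof}
Identify $I_t$ with $(\mathbb Z/2^t\mathbb Z)^2$. The Margulis--Gabber--Galil graph joins $(x,y)$ to $(x\pm2y,y)$, $(x\pm(2y+1),y)$, $(x,y\pm2x)$ and $(x,y\pm(2x+1))$. It is $8$-regular and its nontrivial eigenvalues are at most $5\sqrt2$ \cite[Section 8]{HLW}. A fixed power of its lazy walk gives permutations $\sigma_1,\dots,\sigma_b$ of $I_t$ such that $f\mapsto b^{-1}\sum_i f\circ\sigma_i$ has norm at most $1/40$ on functions of mean zero. Here $b$ is an absolute power of two. Put $d=4b$. The children of $g$ are the strings $\sigma_i(g)c$ with $i\le b$ and $c\in\{0,1\}^2$. Each node of $I_{t+1}$ occurs as a child exactly $b$ times.

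For (c), let $f(g)$ be the fraction of $c$ with $gc\in U$. Its mean and variance are at most $1/8$. By Chebyshev's inequality, $b^{-1}\sum_if\circ\sigma_i$ exceeds $1/4$ on a set of measure at most $64\cdot40^{-2}/8=\rho$.

Let $V(m)=\F_d^{\,b2^m}$. Starting from the root, we define $\phi_g(S)\in\F_d^{\,b2^{m-t}}$ for $g\in I_t$. If $t<m$, split $\phi_g(S)$ into $2^{m-t-1}$ blocks of $d/2$ symbols. Encode each block by the Reed--Solomon code of length $d$ and dimension $d/2$, and send the $i$th symbol of each codeword to the $i$th child. Each node $g'\in I_{t+1}$ receives $b2^{m-t-1}$ symbols, which form $\phi_{g'}(S)$. This gives (b), and (a) with $L=d^b$.
\end{proof}

\subsection{A colouring of pairs}

For a finite field $K$ of characteristic two and $\alpha,\alpha'\in K^3$, put
\[
\langle\alpha,\alpha'\rangle=\alpha_1\alpha_1'+\alpha_2\alpha_2'+\alpha_3+\alpha_3'.
\]
For $g\in K$, let $P_g$ be the symmetric Markov operator that moves from $\alpha$ to a uniform $\alpha'$ with $\langle\alpha,\alpha'\rangle=g$. There are $|K|^2$ such $\alpha'$.

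\begin{lemma}\label{mix}
$P_g$ has norm at most $1/|K|$ on functions of mean zero. After two or more steps from any point, the chain is within total variation distance $|K|^{-2}$ of uniform.
\end{lemma}

\begin{proof}
Write $\alpha=(a,z)\in K^2\times K$. Two steps lead to $(a'',z+a'\cdot(a+a''))$, with $a',a''$ independent and uniform. Given $a''\ne a$, the last coordinate is uniform. If $a''=a$, we are back at $\alpha$. Hence $P_g^2=J+|K|^{-2}(I-\Pi)$, where $J$ averages over $K^3$ and $\Pi$ averages over the last coordinate. Both claims follow.
\end{proof}

\subsection{Certifying quadratic equations by equalities}

Put $k=2d+4$. Let $V$ be a finite $\F_2$-space and let $Q^1,Q^2:V^k\to V$ have degree at most two over $\F_2$. Their \emph{gadget space} is the set of all tuples
\[
(c_\omega)_{\omega\in\F_2^3},\qquad (e_1,\dots,e_k,o_0,o_1,o_2),\qquad (z_\omega)_{\omega\in\F_2^3\setminus\{0\}}
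\]
of elements of $V$ such that $\omega\mapsto c_\omega$ is affine, $o_\iota=o_0+Q^\iota(e_1,\dots,e_k)$ for $\iota=1,2$, and $\sum_\omega z_\omega=0$. The $p=k+18$ entries are called \emph{ports}. Each port is uniformly distributed on $V$. We call $c_0$ \emph{port $0$}, or the \emph{label}, and also denote it by $x$.

Let $\Omega$ be the product of the gadget space and any nonempty finite set. A \emph{$\iota$-certificate} for $u_1,\dots,u_k\in\Omega$ consists of $k+9$ elements $y_1,\dots,y_k$, $(y_\omega)_{\omega\ne0}$, $y$, $y'$ of $\Omega$ such that, for all $i$ and all $\omega\neq0$,
\begin{equation}\label{cert}
x(u_i)=x(y_i),\quad c_\omega(y_i)=e_i(y_\omega),\quad o_0(y_\omega)=z_\omega(y),\quad o_\iota(y_\omega)=z_\omega(y').
\end{equation}
The form of this system does not depend on $V$, $Q^1$ or $Q^2$.

\begin{lemma}\label{gadget}
If a $\iota$-certificate exists, then $Q^\iota(x(u_1),\dots,x(u_k))=0$. Conversely, suppose that this equation holds and that $B\subseteq\Omega$ satisfies $\mu(B)<1/(k+9)$ and $\mu(B\mid x=x(u_i))<1/(k+9)$ for all $i$. Then some $\iota$-certificate avoids $B$.
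\end{lemma}

\begin{proof}
A polynomial of degree at most two sums to zero over $\F_2^3$. So for any $y_1,\dots,y_k$,
\begin{equation}\label{cube}
Q^\iota(x(y_1),\dots,x(y_k))=\sum_{\omega\ne0}Q^\iota(c_\omega(y_1),\dots,c_\omega(y_k)).
\end{equation}
Under \eqref{cert}, the right side is $\sum_\omega(z_\omega(y)+z_\omega(y'))=0$.

For the converse, choose the $y_i$ and $y$ independently and uniformly, subject to $x(y_i)=x(u_i)$. For each $\omega\ne0$, the tuple $(c_\omega(y_1),\dots,c_\omega(y_k),z_\omega(y))$ is uniform in $V^{k+1}$. Choose $y_\omega$ uniformly subject to the two middle conditions of \eqref{cert}. Then $y_\omega$ is uniform in $\Omega$. By \eqref{cube}, the vector $(o_\iota(y_\omega))_\omega$ is $(z_\omega(y))_\omega$ plus a zero-sum vector independent of $y$, so it is a uniform zero-sum vector. Hence $y'$, chosen uniformly subject to the last condition, is also uniform in $\Omega$. A union bound finishes the proof.
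\end{proof}

\section{The construction}

\paragraph{Links and the frame.}
A \emph{short link} from $u$ to $v$ is the directed graph $u\to w_1\to w_2\leftarrow w_1'\leftarrow v$. A \emph{long link} is $u\to w_1\to w_2\leftarrow w_2'\leftarrow w_1'\leftarrow v$. Inner variables of links are always new. The \emph{frame} consists of $u$, $v$ and $d/2$ long links from $u$ to $v$. It has $2d+2=k-2$ variables.

\paragraph{The clock.}
Let $\zeta$ generate $\F_q^\times$, and put $h=q-2$ and $V_*=\F_q^3$. Regard $\F_q$ as a subspace of $V_*$. Let $\Omega_*$ be the gadget space of
\[
Q_*^1(\alpha^1,\dots,\alpha^k)=\langle\alpha^1,\alpha^2\rangle+\zeta\langle\alpha^3,\alpha^4\rangle,\qquad
Q_*^2(\alpha^1,\dots,\alpha^k)=\langle\alpha^1,\alpha^2\rangle+\zeta^h .
\]

\paragraph{The levels.}
Let $C$ be a large absolute constant, and let $m_0$ be an absolute constant that is large in terms of $d$, $L$ and $C$. Put $m_j=\lfloor2^{m_{j-1}/C}\rfloor$ and $V_j=V(m_j)$. Then $m_{j+1}>m_j$, $m_{j+2}\ge2^{m_j}$ and $\dim V_{j-1}\ge m_j^C$.

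For $1\le j\le h$, let $K_j$ be the field of order $2^{2m_j+1}$, identified linearly with $\F_2^{2m_j+1}$. Regard a node $g$ of the depth-$m_j$ code as the element $0\cdots01g$ of $K_j$. The leaves form exactly half of $K_j$. For $x\in V_{j-1}$, let $\hat x\in K_j^3$ be its first $3(2m_j+1)$ bits, and put $\tau_j(x,x')=\langle\hat x,\hat x'\rangle$.

An assignment of elements of $V_{j-1}$ to the variables of the frame \emph{supports} a non-leaf node $g$ if $\tau_j$ is constant on the arcs of each link, and the $d/2$ constants are children of $g$ in distinct positions. Define two predicates of such an assignment:
\begin{itemize}
\item $\Phi_j^1$: the value of $\tau_j$ on the pair $(u,v)$ is a non-leaf node, and this node is supported;
\item $\Phi_j^2$: the root is supported.
\end{itemize}
Both have Boolean circuits of size polynomial in $m_j$, hence with fewer than $m_j^C$ gates of fan-in at most two. Introduce a bit and a quadratic equation for each gate, and one equation saying that the output is $1$. This gives maps $\widetilde Q^\iota:V_{j-1}^{k-2}\times V_{j-1}\to V_{j-1}$ of degree at most two such that $\Phi_j^\iota(\mathbf x)$ holds if and only if $\widetilde Q^\iota(\mathbf x,z)=0$ for some $z$. Put
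\[
Q_{j-1}^\iota(\mathbf x,z,z')=\widetilde Q^\iota(\mathbf x,z+z'),
\]
and put $Q_h^\iota=0$. For $0\le j\le h$, let $\Omega_j$ be the gadget space of $Q^1_j,Q^2_j$ over $V_j$.

\paragraph{The structure.}
Let $\Omega=\Omega_*\times\Omega_0\times\dots\times\Omega_h$. For $j\in\{*,0,\dots,h\}$, let $\pi_j^a(u)$ be port $a$ of coordinate $j$ of $u$, and put $x_j=\pi_j^0$. Put $\ch(u,v)=\langle x_*(u),x_*(v)\rangle$. The pair $(u,v)$ has \emph{level} $j\in\{0,\dots,h\}$ if $\ch(u,v)=\zeta^j$. A pair has at most one level. The \emph{task} of a pair of level $j\ge1$ is $\tau_j(x_{j-1}(u),x_{j-1}(v))$. For each port $a$ define five relations:
\begin{itemize}
\item $\sC_i^a(u,v)$, for $i=1,2,3$: the vectors $\pi_*^a(u),x_*(v)\in\F_q^3$ have the same $i$th entry;
\item $\sE^a(u,v)$: the pair has a level $j$, and $\pi_j^a(u)=x_j(v)$;
\item $\sM^a(u,v)$: the pair has a level $j\ge1$, its task is a node $g$, and $\phi_g(\pi_j^a(u))=\phi_g(x_j(v))$.
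\end{itemize}

\paragraph{The rules.}
Let $\sR\in\{\sC_1,\sC_2,\sC_3,\sE,\sM\}$. An \emph{$\sR$-link from $(u,a)$ to $(v,a')$} is a link carrying the symbol $\sR^a$ on the arc leaving $u$, the symbol $\sR^{a'}$ on the arc leaving $v$, and $\sR^0$ on its other arcs.

A \emph{level test} of type $\iota$ on a list of $k$ variables is the following set of atoms. Introduce $k+9$ new variables for a $\iota$-certificate, and replace each equality of two ports in \eqref{cert} by an $\sE$-link between those ports. A \emph{clock test} is defined in the same way, except that each equality is replaced by a $\sC_1$-link, a $\sC_2$-link and a $\sC_3$-link. Shorter lists are padded to length $k$ by repeating a variable.

For each port $a$ and each $\iota\in\{1,2\}$ there is an \emph{inference rule}. Its conclusion is $\sM^a(u,v)$ if $\iota=1$, and $\sE^a(u,v)$ if $\iota=2$. Its premises are:
\begin{enumerate}
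\item[(R1)] the frame, with each link an $\sM$-link from $(u,a)$ to $(v,0)$;
\item[(R2)] a level test of type $\iota$ on the variables of the frame and two new variables;
\item[(R3)] a clock test of type $1$ on the four ends of $e,e'$, whenever $e$ is $(u,v)$ or an arc of (R1), and $e'$ is an arc of (R2).
\end{enumerate}
The \emph{final rule} has conclusion ``false''. Its premises are $\sE^0(u,v)$ and a clock test of type $2$ on $u,v$.

The frame together with the pair $uv$ is bipartite. Put all other variables that are not inner variables of links on one side. Then choose each remaining link short or long so that the whole rule is bipartite. The symbols and rules do not depend on $q$.

\begin{proof}[Proof of Theorem \ref{rules}(i)]
Suppose the premises of an inference rule hold. The three $\sC_i$-links between two ports force equality of those ports in coordinate $*$. So (R3) and Lemma \ref{gadget} give $\ch(e)=\zeta\ch(e')$ for all $e,e'$ in (R3). The arcs of (R1) satisfy $\sM$-relations, so they and $(u,v)$ have a common level $j\ge1$, and all arcs of (R2) have level $j-1$.

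The $\sE$-links therefore force the equalities \eqref{cert} in coordinate $j-1$. By Lemma \ref{gadget}, the labels $x_{j-1}$ of the frame satisfy $\Phi_j^\iota$. They support a node $g$, which is the task of $(u,v)$ if $\iota=1$ and the root if $\iota=2$. The $\sM$-links give $\phi_{g'}(\pi_j^a(u))=\phi_{g'}(x_j(v))$ for $d/2$ children $g'$ of $g$. By Lemma \ref{code}, the conclusion holds. So no inference rule is violated.

Likewise, in a violation of the final rule the pair $(u,v)$ has level $h$, and so $x_h(u)=x_h(v)$. This has probability $1/|V_h|\le1/m_h\le1/\tow(q/3)$.
\end{proof}

\section{The deduction survives edits}

We now prove Theorem \ref{rules}(ii). Suppose that relations $\sR'$ satisfy $|\sR\setminus\sR'|\le\kappa|\Omega|^2/q$ and violate no rule. An atom, link or test, with elements of $\Omega$ assigned to its variables, is \emph{present} if it holds in the primed structure. An atom is \emph{lost} if it holds in the original structure but is not present. Put
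\[
\theta=\frac1{1000kL},\qquad \beta_j=\frac6{\theta^2q^2}+\frac{3(m_j+1)}{\theta^2|K_j|}\quad(1\le j\le h).
\]
As $m_0$ and $q$ are large, $p\sum_j\beta_j\le\theta/2$. We take $\kappa$ small in terms of $\theta$ and $m_0$. Constants in $O(\kappa)$ do not depend on $q$ or $\kappa$.

\subsection{Walks}

A \emph{terminal} is a pair $(u,a)$ of an element and a port. A \emph{walk} from it is a random sequence $w_0=u,w_1,w_2,w_3$. Put $a_0=a$ and $a_1=a_2=a_3=0$. Each $w_{s+1}$ is chosen uniformly from a set called the \emph{range}, subject to a condition on the pair $(w_s,w_{s+1})$. The kinds of walks are listed below. In the last three rows $j\ge1$, $g$ is a node of the depth-$m_j$ code, and $S=\pi_j^a(u)$.
\begin{center}
\begin{tabular}{llll}
walk & range: all $w$ with & condition on the pair & $\sR$\\ \hline
$i$th clock walk & $x_*(w)_i=\pi_*^a(u)_i$ & none & $\sC_i$\\
level-$0$ walk & $x_0(w)=\pi_0^a(u)$ & level $0$ & $\sE$\\
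$g$-walk, $g$ a leaf & $\phi_g(x_j(w))=\phi_g(S)$ & level $j$, task $g$ & $\sM$\\
$g$-walk, $g$ the root & $x_j(w)=S$ & level $j$, task $g$ & $\sE$\\
$g$-walk, other $g$ & $x_j(w)=S$ & level $j$, task $g$ & $\sM$
\end{tabular}
\end{center}
The \emph{atoms of the walk} are $\sR^{a_s}(w_s,w_{s+1})$ for $s=0,1,2$. They hold in the original structure. For each fixed kind of walk and each port, if $u$ is uniform in $\Omega$ then so is every $w_s$.

At level $j\ge1$, define the \emph{address} $\ad(w)=(x_*(w),\hat x_{j-1}(w))\in\F_q^3\times K_j^3$. It is independent of coordinate $j$. Along a $g$-walk the addresses form a Markov chain with operator
\[
T_g=P_{\zeta^j}\otimes P_g .
\]
Given its address, $w_s$ is uniform among the elements of the range with that address, for $s\ge1$. The same holds for the level-$0$ walk, with $x_*$ as the address. By Lemma \ref{mix}, in every kind of walk both $w_2$ and $w_3$ are within total variation distance $1/10$ of uniform on the range.

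\begin{lemma}\label{meet}
Take walks of the same kind and with the same range from two terminals. Suppose each is ``successful'' with probability at least $3/4$. Then the terminals are joined by a short link and by a long link, each made of initial segments of two successful walks.
\end{lemma}

\begin{proof}
For either terminal and $s\in\{2,3\}$, the values of $w_s$ on successful walks cover at least $3/4-1/10>1/2$ of the range. Any two such sets intersect.
\end{proof}

\subsection{Direct damage}

Let $B_*$ be the set of $u$ such that some clock walk from some $(u,a)$ uses a lost atom with probability greater than $1/4$. For uniform $u$, each step is uniform on a relation of density $1/q$, so it is lost with probability at most $\kappa$. By Markov's inequality, $B_*$ and
\[
A_*=B_*\cup\{u:\mu(B_*\mid x_*=x_*(u))>\theta\}
\]
have measure $O(\kappa)$. Lemma \ref{gadget} with $B=B_*$, followed by Lemma \ref{meet}, gives:
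\begin{quote}
\textbf{(Clock)} If the labels $x_*$ of $k$ elements outside $A_*$ satisfy $Q_*^\iota=0$, then these elements extend to a present clock test of type $\iota$.
\end{quote}

Let $D_0$ be the set of $u$ such that, for some $a$, the level-$0$ walk from $(u,a)$ has probability greater than $1/4$ of using a lost atom or visiting $A_*$. For uniform $u$, each step is uniform on a set of pairs of density $1/(q|V_0|)$. Hence $\mu(D_0)=O(\kappa)$.

For $j\ge1$, let $D_j$ be the set of $u$ such that, for some $a$, the $g$-walk from $(u,a)$ with a uniformly random leaf $g$ of level $j$ uses a lost atom with probability greater than $\theta$. For uniform $u$, a given step equals a given pair with probability at most
\[
\frac2{|K_j|}\cdot\frac1{|\Omega|}\cdot\frac{q|K_j|L}{|\Omega|}=\frac{2qL}{|\Omega|^2},
\]
since $g$ must be the task of the pair. The probability is zero unless the pair has level $j$. So each lost atom contributes to only one level, and $\sum_{j\ge1}\mu(D_j)\le6pL\kappa/\theta$. Thus
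\[
D=A_*\cup D_0\cup\dots\cup D_h
\]
has measure $O(\kappa)$, and we may assume $\mu(D)\le\theta/2$.

For $0\le j\le h$, define
\begin{align*}
X_j&=\{S\in V_j:\mu(D\mid x_j=S)>\theta\},\\
Y_j&=\{u:\pi_j^a(u)\in X_j\text{ for some }a\},\\
Y_j'&=\{u:\mu(Y_j\mid x_j=x_j(u))>\theta\}.
\end{align*}
The labels $x_0,\dots,x_h$ are independent. So the functions $\Ex[1_D\mid x_j]-\mu(D)$ are projections of $1_D$ onto mutually orthogonal subspaces. The inequalities of Bessel and Chebyshev give $\sum_j\mu(X_j)\le4\mu(D)/\theta^2$. Also $\mu(Y_j)\le p\mu(X_j)$ and $\mu(Y_j')\le\mu(Y_j)/\theta$. For small $\kappa$, therefore,
\[
\sum_j\bigl(\mu(Y_j)+\mu(Y_j')\bigr)\le\theta/2 .
\]
Membership in $Y_j$ or $Y_j'$ depends only on coordinate $j$.

\subsection{Induction on the level}

Put $Z_0=\emptyset$. For $j\ge1$ we shall construct $Z_j\subseteq\Omega$ such that
\begin{equation}\label{Z}
Z_j\text{ depends only on coordinates }*,\,j-1,\,j,\qquad \mu(Z_j\mid x_j=S)\le p\beta_j\text{ for all }S.
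\end{equation}
Define
\[
N_j=\bigcup_{0\le i<j}(Y_i\cup Y_i'\cup Z_i),\qquad A_j=D\cup N_j,\qquad B_j=A_j\cup Y_j\cup Z_j ,
\]
so that $A_{j+1}=B_j\cup Y_j'$. The sets $Z_j$ will be chosen so that the following holds.
\begin{quote}
\textbf{(Eq$_j$)} If $u,v\notin B_j$ and $\pi_j^a(u)=\pi_j^{a'}(v)$, then there are present $\sE$-links from $(u,a)$ to $(v,a')$, both short and long, whose arcs have level $j$ and whose elements avoid $A_*$.
\end{quote}

We first record some bounds, valid as soon as the sets in them are defined. We have $\mu(N_j)\le\theta$, $\mu(A_j)\le 2\theta$ and $\mu(B_j)\le2\theta$. The set $N_j$ is independent of coordinate $j$; this is what stops errors from multiplying. Hence
\begin{align}
\mu(A_j\mid x_j=S)&\le2\theta&&\text{for }S\notin X_j,\label{fibreA}\\
\mu(B_j\mid x_j=x_j(u))&\le4\theta&&\text{for }u\notin A_{j+1}.\label{fibreB}
\end{align}
For \eqref{fibreB}, combine \eqref{Z} and \eqref{fibreA} with $u\notin Y_j\cup Y_j'$.

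Statement (Eq$_0$) follows from the definition of $D_0$ and Lemma \ref{meet}. Fix $j\ge1$ and assume that $Z_0,\dots,Z_{j-1}$ have been constructed and that (Eq$_{j-1}$) holds. Write $m=m_j$. From now on, nodes, walks and addresses belong to level $j$.

The \emph{value} of a terminal $(u,a)$ is $\pi_j^a(u)$. A $g$-walk is \emph{successful} if it avoids $A_j$ and its atoms are present. A terminal \emph{knows} $g$ if its $g$-walk is successful with probability at least $3/4$. It is \emph{ready} for a non-leaf node $g$ if it knows at least $3d/4$ children of $g$. The element of a ready terminal necessarily lies outside $A_j$.

\begin{lemma}\label{infer}
Let $g$ be a non-leaf node. If all four terminals $(w_s,a_s)$ of a $g$-walk are ready for $g$, then the walk is successful.
\end{lemma}

\begin{proof}
Consider consecutive terminals $(u,a)$ and $(v,0)$ of the walk. They have the same value and know at least $d/2$ children in common. For each such child, Lemma \ref{meet} gives a present long $\sM$-link that avoids $A_j$ and whose arcs have level $j$ and that child as task. This gives (R1). The labels $x_{j-1}$ of this frame satisfy $\Phi_j^\iota$, where we take $\iota=2$ if $g$ is the root and $\iota=1$ otherwise.

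The labels $x_{j-1}(w)$ with $w\notin A_j$ cover more than half of $V_{j-1}$, so every vector is a sum of two of them. We can therefore add two elements outside $A_j$ so that the $k$ labels satisfy $Q_{j-1}^\iota=0$. By \eqref{fibreB} at level $j-1$ and Lemma \ref{gadget}, there is a certificate avoiding $B_{j-1}$. Since $B_{j-1}\subseteq A_j$, statement (Eq$_{j-1}$) gives (R2), with all arcs of level $j-1$ and all elements outside $A_*$. Then (Clock) gives (R3). The inference rule is not violated, so its conclusion is present. This conclusion is the atom of the walk on $(u,v)$.
\end{proof}

\begin{lemma}\label{root}
For each $S\in V_j\setminus X_j$ there is a set $U(S)$ of addresses, of measure at most $\beta_j$, such that every terminal $(u,a)$ of value $S$ with $u\notin A_j$ and $\ad(u)\notin U(S)$ knows the root.
\end{lemma}

\begin{proof}
For a function $f:\F_q^3\times K_j^3\to[0,1]$, let $\bar f$ be its average over the second factor. Write $P=P_{\zeta^j}$. Then $T_g^s\bar f=P^s\bar f$, which does not depend on $g$. For $s\ge1$, Lemma \ref{mix} gives $\|T_g^sf-P^s\bar f\|_2\le1/|K_j|$ and $\|P^s\bar f-\Ex f\|_2\le1/q$. Chebyshev's inequality yields two facts about $[0,1]$-valued functions.
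\begin{enumerate}
\item[(S1)] Given functions $f_g$ indexed by some of the nodes, outside a set of addresses of measure at most $3/(\theta^2|K_j|)$ we have $T_g^sf_g\le P^s\bar f_g+\theta$ for all these $g$ and $s=1,2,3$.
\item[(S2)] Given $f$, outside a set of measure at most $3/(\theta^2q^2)$ we have $P^s\bar f\le\Ex f+\theta$ for $s=1,2,3$.
\end{enumerate}
We construct sets $U_m\subseteq U_{m-1}\subseteq\dots\subseteq U_0$ of measure at most $\beta_j$ such that:
\begin{quote}
(K$_t$) Every terminal $(u,a)$ of value $S$ with $u\notin A_j$ and $\ad(u)\notin U_t$ knows at least $7/8$ of the nodes of $I_t$.
\end{quote}
Then $U(S)=U_0$ is as required.

\emph{The leaves.} Let $f(\alpha)=\mu(A_j\mid\ad=\alpha)$, so $\Ex f\le2\theta$. Let $U_m$ be the union of the exceptional sets in (S1), with all $f_g=f$, and in (S2). Outside $U_m$ we have $T_g^sf\le4\theta$. The range of a leaf walk has measure at least $1/L$ and is independent of the address. So a leaf walk from a terminal as in (K$_m$) visits $A_j$ with probability at most $12L\theta$. As $u\notin D_j$, its failure probability, averaged over the leaves, is at most $\theta+12L\theta\le1/32$. Markov's inequality gives (K$_m$).

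\emph{From $t$ to $t-1$.} For an address $\alpha$, take $w$ uniformly subject to $\ad(w)=\alpha$ and $x_j(w)=S$. For $g\in I_{t-1}$ put
\begin{align*}
F_t(\alpha)&=\Pr[\,w\in A_j\text{ or }\alpha\in U_t\,],\\
n_g(\alpha)&=\Pr[\,w\notin A_j,\ \alpha\notin U_t,\text{ and }(w,0)\text{ is not ready for }g\,].
\end{align*}
Then $f_g=F_t+n_g$ takes values in $[0,1]$. By \eqref{fibreA}, $\Ex F_t\le2\theta+\beta_j\le3\theta$. By (K$_t$) and Lemma \ref{code}(c), $\Ex_g\,n_g(\alpha)\le\rho$ for every $\alpha$.

Let $\Delta_t$ be the exceptional set in (S1) for these $f_g$. Let $\Lambda_t$ be the set where $P^s\bar F_t>4\theta$ for some $s\in\{1,2,3\}$. By (S2), $\mu(\Lambda_t)\le3/(\theta^2q^2)$. Put $U_{t-1}=U_t\cup\Delta_t\cup\Lambda_t$. Since $F_m\le F_{m-1}\le\dots\le F_t$, we have $\Lambda_m\subseteq\dots\subseteq\Lambda_t$. Therefore
\[
U_{t-1}=U_m\cup\Lambda_t\cup\Delta_t\cup\dots\cup\Delta_m ,
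\]
which has measure at most $\beta_j$.

Take a terminal $(u,a)$ as in (K$_{t-1}$), with address $\alpha$. The probability that its $g$-walk has some $(w_s,0)$, $s\ge1$, not ready for $g$ is at most $\sum_{s=1}^3T_g^sf_g(\alpha)$. As $\alpha\notin\Delta_t\cup\Lambda_t$, the average of this sum over $g\in I_{t-1}$ is at most
\[
\sum_{s=1}^3\bigl(\theta+P^s\bar F_t(\alpha)+P^s(\Ex_g\bar n_g)(\alpha)\bigr)\le3(5\theta+\rho)\le6\rho .
\]
So the sum exceeds $1/4$ for at most a $24\rho$ fraction of the nodes $g$. By (K$_t$) and Lemma \ref{code}(c), $(u,a)$ itself is ready for all but a $\rho$ fraction. By Lemma \ref{infer}, it knows all but a $25\rho=1/8$ fraction. This proves (K$_{t-1}$).
\end{proof}

Let $Z_j$ be the set of $u$ such that, for some port $a$, the value $S=\pi_j^a(u)$ lies outside $X_j$ and $\ad(u)\in U(S)$. The address is independent of coordinate $j$, so \eqref{Z} holds. If $u\notin B_j$, then every terminal $(u,a)$ knows the root. Root walks carry $\sE$-atoms, so Lemma \ref{meet} gives (Eq$_j$). This completes the induction.

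Finally, choose $u\notin B_h$. Applying (Eq$_h$) to $(u,0)$ and itself gives a present atom $\sE^0(u,w)$ of level $h$ with $u,w\notin A_*$. By (Clock), the final rule is violated. This contradiction proves Theorem \ref{rules}. \qed

\section{From rules to one forbidden pattern}

Implied constants in this section do not depend on $q$, $\epsilon$ or $n$.

\subsection{A single bipartite graph}

Take a complete bipartite graph with equal sides $\Sigma_1,\Sigma_2$, and put $\Sigma=\Sigma_1\cup\Sigma_2$. Orient each edge and label it with a relation symbol. An \emph{embedding} of a rule is an injection of its variables into $\Sigma$ that sends each atom, including the conclusion, to an arc with the same symbol and direction. We fix a choice with two properties:
\begin{itemize}
\item every rule has an embedding;
\item for a rule with conclusion $\sR(u,v)$, every arc labelled $\sR$ is the image of $(u,v)$ under some embedding.
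\end{itemize}
Random orientations and labels work when $|\Sigma|$ is a large constant. Indeed, since rules are bipartite, each of the $O(|\Sigma|^2)$ requirements has linearly many independent trials, each with a fixed positive chance of success.

Let $G_0$ be the bipartite graph on $\Sigma\times\Omega$ that joins $(\sigma,u)$ to $(\sigma',v)$ when $(\sigma,\sigma')$ is an arc labelled $\sR$ and $\sR(u,v)$ holds. A \emph{transversal} has one vertex in each class $\{\sigma\}\times\Omega$, and so induces a graph on $\Sigma$. A graph $F$ on $\Sigma$, not necessarily bipartite, is \emph{bad} if some embedding of a rule sends all premises to edges of $F$, and sends the conclusion, if it is an atom, to a non-edge.

\begin{lemma}\label{partite}
\begin{enumerate}
\item[(i)] An $O(1/\tow(q/3))$ fraction of the transversals induce a bad graph in $G_0$.
\item[(ii)] Let $G_0'$ differ from $G_0$ in at most $\kappa|\Omega|^2/(2q)$ pairs, and let $T$ be a set of at most $\kappa|\Omega|/(4q)$ vertices. Then some transversal avoiding $T$ induces a bad graph in $G_0'$.
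\end{enumerate}
\end{lemma}

\begin{proof}
Part (i) is Theorem \ref{rules}(i) and a union bound over embeddings.

For (ii), call $u\in\Omega$ \emph{alive} if no $(\sigma,u)$ lies in $T$. Let $\sR'$ consist of the pairs $(u,v)$ of alive elements such that $(\sigma,u)(\sigma',v)$ is an edge of $G_0'$ for \emph{every} arc $(\sigma,\sigma')$ labelled $\sR$. Then $|\sR\setminus\sR'|\le\kappa|\Omega|^2/(2q)+2|T||\Omega|\le\kappa|\Omega|^2/q$, so some rule has a violation. All its elements are alive, because every variable occurs in a premise.

If the conclusion is $\sR(u,v)$, choose an arc witnessing $(u,v)\notin\sR'$ and extend it to an embedding. Otherwise take any embedding. Place each element of the violation in the class given by the embedding, and fill the other classes with vertices outside $T$. This transversal induces a bad graph.
\end{proof}

\subsection{Proof of Theorem \ref{main}(a)}

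Put $\ell=\lceil5\log_2r\rceil$. Almost every $H$ has the following properties.
\begin{enumerate}
\item[(H1)] Every graph on $|\Sigma|$ vertices is an induced subgraph of $H$.
\item[(H2)] Every induced bipartite subgraph has at most $\ell$ vertices.
\item[(H3)] $H$ stays connected after deleting any set of at most $\ell$ vertices.
\item[(H4)] For any two vertices, more than $\ell$ other vertices are adjacent to exactly one of them.
\item[(H5)] If $|W|\ge r-\ell$, then only the identity permutation of $V(H)$ preserves adjacency and non-adjacency on all pairs meeting $W$.
\end{enumerate}
The first four are standard. For (H5), let a permutation $\psi$ move $t>0$ vertices. There are at least $tr/3$ pairs $\{x,y\}$ with $\psi(x)\ne x$ and $y\in W\setminus\{x,\psi(x)\}$, and none is fixed by $\psi$. The constraints between these pairs and their images form paths and cycles, so we can select at least half of them that are independent. The probability that (H5) fails is thus at most $(r+1)^\ell\sum_{t\ge1}r^{2t}2^{-tr/6}=o(1)$.

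Fix such an $H$. For each bad $F$, fix an induced embedding $e_F:\Sigma\to V(H)$ of $F$. For $x=e_F(\sigma)$, write $U_{F,x}=\{\sigma\}\times\Omega$. For every other $x\in V(H)$, add to $G_0$ a new \emph{anchor class} $U_{F,x}$ of $|\Omega|$ vertices. Join $U_{F,x}$ completely to $U_{F,y}$ whenever $xy\in E(H)$ and at least one of the two is an anchor class. Add no other edges. The resulting graph $G_1$ has $N=O(|\Omega|)$ vertices. For $n\ge N$, obtain an $n$-vertex graph $G$ by blowing up each vertex of $G_1$ to an independent set of size $\lfloor n/N\rfloor$ or $\lceil n/N\rceil$.

\emph{$G$ has few copies.} An induced embedding of $H$ in $G$ projects to a map $\chi:V(H)\to V(G_1)$ that preserves adjacency and non-adjacency. Let $W$ be the set of vertices mapped to anchor classes. Since $G_0$ is bipartite, (H2) gives $|W|\ge r-\ell$. By (H3), all these anchor classes belong to one $F$.

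Define $\psi$ by $\chi(x)\in U_{F,\psi(x)}$. It preserves adjacency and non-adjacency on pairs meeting $W$. So it is injective by (H4), and it is the identity by (H5). Thus $\chi\circ e_F$ is a transversal inducing $F$. By Lemma \ref{partite}(i), there are $O(N^r/\tow(q/3))$ such maps $\chi$. Each has at most $(2n/N)^r$ lifts, so $G$ has induced $H$-density $O(1/\tow(q/3))$.

\emph{$G$ is far.} Let $G'$ differ from $G$ in at most $\epsilon n^2$ pairs. Choosing a random representative of each blown-up vertex, we find an induced subgraph $G_1'$ of $G'$ that differs from $G_1$ in at most $4\epsilon N^2=O(\epsilon|\Omega|^2)$ pairs.

Now choose one random vertex from each anchor class of $G_1'$. The probability that some pair of chosen vertices was edited is $O(\epsilon)$. Let $T$ be the set of vertices of $\Sigma\times\Omega$ that form an edited pair with a chosen vertex. Its expected size is $O(\epsilon|\Omega|)$. So we can fix a choice with no edited pair among the chosen vertices and with $|T|=O(\epsilon|\Omega|)$.

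If $\epsilon\le c_1/q$ for a small constant $c_1=c_1(H)$, Lemma \ref{partite}(ii) gives a transversal that avoids $T$ and induces a bad graph $F$ in $G_1'$. Together with the chosen anchor vertices of $F$, it induces $H$. So $G$ is $\epsilon$-far from being induced $H$-free. Taking $q$ to be the power of two in $(c_1/(2\epsilon),c_1/\epsilon]$ completes the proof. \qed

\begin{proof}[Proof of Corollary \ref{test}]
The upper bound follows from Theorem \ref{main}(b) by sampling. For the lower bound, take $G$ as above with $n$ very large. Put $\delta=1/\tow(c/\epsilon)$ and $t=\lfloor\delta^{-1/(2r)}\rfloor$. Sample $v_1,\dots,v_t\in V(G)$ independently. Give each of $n$ new vertices an independent uniform index in $[t]$, and join vertices with indices $i,i'$ when $v_iv_{i'}\in E(G)$. Call this graph $G^*$. By (H4), an induced copy of $H$ in $G^*$ uses distinct vertices $v_i$. So $G^*$ is induced $H$-free with probability at least $1-t^r\delta\ge1-\sqrt\delta$.

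An algorithm making $Q$ queries touches at most $2Q$ vertices; reveal them as they are touched. In $G^*$ they can be coupled with independent uniform vertices of $G$, with failure probability at most $2Q^2/t$. In a randomly relabelled copy of $G$ the same holds with failure probability at most $2Q^2/n$. A tester distinguishes these two inputs, so $Q=\Omega(\sqrt t)$.
\end{proof}

\subsection{Proof of Theorem \ref{matrix}}

Assume $\{0,1,2\}\subseteq\Gamma$. Order $\Sigma_1$ and $\Sigma_2$, and write $s=|\Sigma_1|=|\Sigma_2|$. Put $\ell=\lceil C_\Gamma\log r\rceil>s$ with $C_\Gamma$ large. By the same union bounds as for graphs, almost every $A$ has these properties.
\begin{enumerate}
\item[(A1)] Every $s\times s$ matrix over $\Gamma$ is an ordered submatrix of $A$.
\item[(A2)] Every $\ell\times\ell$ submatrix contains a $2$.
\item[(A3)] The bipartite graph of nonzero entries stays connected after deleting at most $s$ rows and at most $s$ columns.
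\item[(A4)] Any two rows, and any two columns, differ in more than $\ell$ places.
\item[(A5)] No nontrivial pair of row and column permutations preserves all entries outside a submatrix with at most $s$ rows and at most $s$ columns.
\end{enumerate}
Start with the $0/1$ biadjacency matrix of $G_0$. Call a $\Sigma_1\times\Sigma_2$ matrix $F$ over $\Gamma$ \emph{bad} if its $1$-entries form a bad graph. For each bad $F$, fix an ordered copy of $F$ in $A$. Add an anchor class of $|\Omega|$ rows for each remaining row of $A$, and likewise for columns. Between an anchor class of $F$ and either a class of $G_0$ or another anchor class of $F$, copy the corresponding entry of $A$. Between anchor classes of different $F$, put $0$.

Order the classes so that, for each $F$, its anchor classes and the classes of $G_0$ appear as in $A$. This is possible because these orders agree on the classes of $G_0$. Blow up the resulting square matrix to order $n$.

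The proof of farness is the same as for graphs, with Lemma \ref{partite}(ii) applied to the graph of $1$-entries. It finds an ordered copy of $A$ after any $c_1n^2/q$ edits.

Now consider a copy of $A$, with rows and columns in any order. Let $R_0$ and $C_0$ be the sets of rows and columns of $A$ mapped to classes of $G_0$. By (A2), one of them, say $C_0$, has size less than $\ell$. Two rows of $R_0$ mapped to the same class agree outside $C_0$. So (A4) gives $|R_0|\le s$, and the symmetric argument then gives $|C_0|\le s$.

By (A3), all anchor classes used belong to one $F$. Recording the class of each row and column gives maps from the rows and columns of $A$ to themselves that preserve all entries outside $R_0\times C_0$. They are injective by (A4), and they are identities by (A5). So the copy contains a transversal inducing a bad graph. By Lemma \ref{partite}(i), there are $O(n^{2r}/\tow(q/3))$ copies. Take $q=\Theta(1/\epsilon)$ as before. \qed

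\section{The upper bound}

We prove Theorem \ref{main}(b). Notation in this section is independent of the previous ones. For vertex sets $X,Y$, not necessarily disjoint, let $d(X,Y)$ be the fraction of adjacent pairs in $X\times Y$. The pair is \emph{$\eta$-regular} if passing to subsets of relative size at least $\eta$ changes the density by at most $\eta$.

We use the cylinder lemma of Duke, Lefmann and R\"odl \cite{DLR}. Any product $V_1\times\dots\times V_k$ of vertex sets can be partitioned into at most $4^{k^2\eta^{-5}}$ cylinders $W_1\times\dots\times W_k$ so that all but an $\eta$ fraction of the tuples lie in \emph{regular} cylinders, meaning that all $(W_i,W_j)$ with $i\ne j$ are $\eta$-regular. (While this fails, splitting each irregular cylinder in four raises the mean of $\sum_{i<j}d(W_i,W_j)^2$ by at least $\eta^5$.) Put $\beta(k,\eta)=\eta4^{-k^2\eta^{-5}}$. With probability at least $1-2\eta$, the cylinder containing a random tuple is regular and has $|W_i|\ge\beta(k,\eta)|V_i|$ for all $i$.

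Let $G$ have $n\ge8/\epsilon$ vertices and be $\epsilon$-far from being induced $H$-free. Put
\[
\gamma=\epsilon/4,\qquad\eta=(\gamma/2)^{r^2}/r^2,\qquad\beta_0=\beta(4^r,\eta),\qquad\eta_1=\eta\beta_0/2 .
\]
Let $\Ent$ be the binary entropy function with natural logarithms. For a partition $\mathcal P$ put
\[
\Ent(\mathcal P)=n^{-2}\sum_{X,Y\in\mathcal P}|X||Y|\Ent(d(X,Y))\in[0,\ln2].
\]

\emph{Choosing a partition.} Start with at most $\lceil8/\epsilon\rceil$ parts, each of size at most $\epsilon n/4$. Given $\mathcal P=\{V_1,\dots,V_k\}$, apply the cylinder lemma with $\eta_1$. Let $\mathcal P'$ be the refinement of $\mathcal P$ generated by all sides of all cylinders. Stop if $\Ent(\mathcal P)-\Ent(\mathcal P')\le\epsilon/8$, and otherwise replace $\mathcal P$ by $\mathcal P'$. This stops within $6/\epsilon$ steps. Each step increases $\max(k,1/\eta_1)$ by at most three exponentiations. So the final $\mathcal P$ has $k\le\tow(19/\epsilon)$ parts when $\epsilon$ is small.

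Take the cylinder containing a random tuple. For $i\ne j$ put $p_{ij}=d(V_i,V_j)$ and $\xi_{ij}=d(W_i,W_j)$. Then $\Ex\xi_{ij}=p_{ij}$, so the binary relative entropy satisfies
\[
\Ex\KL(\xi_{ij}\|p_{ij})=\Ent(p_{ij})-\Ex\Ent(\xi_{ij}).
\]
Each $W_i$ is a union of parts of $\mathcal P'$. By concavity,
\[
\Ex\sum_{i\ne j}|V_i||V_j|\KL(\xi_{ij}\|p_{ij})\le n^2(\Ent(\mathcal P)-\Ent(\mathcal P'))\le\epsilon n^2/8 .
\]
Fix an $\eta_1$-regular cylinder with all $|W_i|\ge\beta(k,\eta_1)|V_i|$ for which this sum is at most $\epsilon n^2/4$.

Apply the cylinder lemma with $\eta$ to $4^r$ copies of $W_i$, and then Ramsey's theorem. This gives sets $W_{i,x}\subseteq W_i$, for $x\in V(H)$, of relative size at least $\beta_0$. They are pairwise $\eta$-regular, and their densities are either all at least $1/2$ or all less than $1/2$. For $i\neq j$, the pair $(W_{i,x},W_{j,y})$ is $\eta$-regular with density within $\eta_1$ of $\xi_{ij}$.

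\emph{Editing.} Make $V_i$ a clique in the first case and an independent set in the second. This costs at most $\epsilon n^2/8$ edits. For $i<j$, make $(V_i,V_j)$ empty if $\xi_{ij}<\gamma$, and complete if $\xi_{ij}>1-\gamma$. The standard bound $\KL(\xi\|p)\ge(\sqrt\xi-\sqrt p)^2$ gives $p\le2\xi+2\KL(\xi\|p)$, and the same holds for $1-p$ and $1-\xi$. So this step costs at most
\[
\sum_{i<j}|V_i||V_j|\bigl(2\gamma+2\KL(\xi_{ij}\|p_{ij})\bigr)\le\epsilon n^2/2 .
\]
Finally, move the vertices of all parts smaller than $\epsilon n/(4k)$ into a largest part, and edit their pairs to obey the same prescriptions. This costs at most $\epsilon n^2/4$.

\emph{Counting.} Fewer than $\epsilon n^2$ pairs were changed, so the new graph has an induced copy of $H$. Say that $x\in V(H)$ lies in part $i(x)$. In $G$, the sets $W_{i(x),x}$ are pairwise $\eta$-regular. In each pair, the edges or non-edges required by $H$ have density at least $\gamma/2$. By the usual telescoping counting lemma, a fraction at least $(\gamma/2)^{\binom r2}-\binom r2\eta\ge\eta$ of the tuples in $\prod_xW_{i(x),x}$ have the adjacency pattern of $H$. Each factor has size at least $\beta_0\beta(k,\eta_1)\epsilon n/(4k)$.

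This gives at least $2\delta_0n^r$ tuples, where $\delta_0=1/\tow(19/\epsilon+4)$. At most $r^2n^{r-1}$ of them repeat a vertex. So the induced $H$-density is at least $\delta_0$ if $n\ge r^2/\delta_0$. For every smaller $n$, a single copy of $H$ gives density at least $(\delta_0/r^2)^r$. Both bounds are at least $1/\tow(20/\epsilon)$ for small $\epsilon$. \qed

\section{What remains open}

Our lower bound relies on edits creating new copies, so it says nothing about non-induced removal, and in particular about triangles. The patterns it needs are large, so small cases such as the induced four-cycle are untouched. For ordered matrices we do not prove a matching upper bound. The proof of Theorem \ref{matrix} also uses the third letter, and the true growth rate for ordered binary matrices is not determined here.

\end{document}
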